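\documentclass[11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\epsilon}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}

\title{Averaging, resonant reduction, and Arnold diffusion\\ in analytic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in a generic real-analytic nearly integrable Hamiltonian system with three degrees of freedom the actions drift by an amount independent of the size of the perturbation. The drift occurs for every sufficiently small value of the perturbation parameter, and the perturbation may be required to be a potential. Thus the momentum at which the averaged system is reduced is typically not conserved, even approximately, over infinite time. The main new ingredient is a stability property of invariant curves of twist maps, which lets analytic perturbations do the work of bump functions.
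\end{abstract}

\tableofcontents

\section{Introduction}

Averaging replaces a Hamiltonian system with fast phases by a system with a torus symmetry. The momentum map of this symmetry is conserved, and fixing its value lowers the number of degrees of freedom. Yang and Khesin \cite{YK} showed that for a natural system with one fast phase the usual averaged equations are exactly this symplectic reduction. They also observed that the reduction makes sense for a torus of any dimension, while resonances prevent one from extending the approximation theorem. The construction rests on the premise that the true motion keeps the momentum near the value at which one reduces. Does it do so for all time?

The basic model for this question is a nearly integrable system
\begin{equation}\label{eq:H}
H(\theta,p)=h(p)+\e f(\theta,p),\qquad \theta\in\T^n,
\end{equation}
whose momentum is the vector of actions $p$. For $n=2$ and isoenergetically nondegenerate $h$ the answer is positive by KAM theory \cite{AKN}. For $n\ge3$, analytic $H$ and convex $h$, the actions change little during an exponentially long time \cite{Nek}. Arnold \cite{Arn} gave an example in which they eventually move by a distance independent of $\e$, and he conjectured that this is typical.

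For convex $h$ and finitely smooth $f$ such a drift is now known. Following Mather's announcement \cite{Mat2}, Bernard, Kaloshin and Zhang \cite{BKZ} obtained it in all dimensions. For $n=3$, Cheng \cite{Che} and Kaloshin and Zhang \cite{KZ} obtained trajectories that also cross double resonances. These theorems concern generic pairs $(f,\e)$, and their proofs use perturbations with small support.

In the analytic category, genericity has been proved when the hyperbolic structure is present from the start. Gelfreich and Turaev \cite{GT} treat maps with a transverse homoclinic cylinder, and Chen and de la Llave \cite{CL} treat a priori unstable systems. In \eqref{eq:H} the hyperbolicity is created by the perturbation, and separatrices split by exponentially small amounts. As far as we know, the drift had been established here only for specially constructed analytic perturbations, such as those of \cite{Arn,Bes}.

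Below we prove it for generic analytic perturbations in the first dimension where it can occur. The following is an abbreviated version of Theorem \ref{thm:main}. The Banach space $\cB$ consists of functions bounded and holomorphic in a fixed complex neighbourhood of the real phase space.

\begin{theorem}\label{thm:A}
Let $n=3$, let $h$ be real-analytic, and suppose that the surface $\{h=E\}$ has a regular point of nonzero Gaussian curvature. Then for every $f$ in a residual subset of $\cB$ there are $\delta>0$ and $\e_0>0$ such that, for every $\e\in(0,\e_0)$, the level $\{H=E\}$ contains a trajectory with
$$|p(t_1)-p(t_0)|\ge\delta\quad\text{for some }t_0,t_1 .$$
\end{theorem}

No small values of $\e$ are excluded, and $h$ need not be convex. The result also holds within the class of natural systems, where it takes the following form (see Theorem \ref{thm:natural}).

\begin{theorem}\label{thm:B}
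For a generic real-analytic potential $V$ on $\T^3$ there is $\delta>0$ such that every sufficiently high energy level of $\frac12|p|^2+V(\theta)$ contains a trajectory along which the direction of the velocity turns by at least $\delta$.
\end{theorem}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[box/.style={draw,rounded corners,text width=7em,align=center,minimum height=3.6em},>=stealth]
\node[box] (a) at (0,0) {analytic system near a resonance};
\node[box] (b) at (5.4,0) {system with a $\T^2$-symmetry};
\node[box] (c) at (10.8,0) {pendulum};
\node[box] (d) at (10.8,-2.5) {invariant cylinder};
\node[box] (e) at (5.4,-2.5) {all tori on it are split};
\node[box] (f) at (0,-2.5) {drift of the momentum};
\draw[->] (a)--node[above]{\small averaging}(b);
\draw[->] (b)--node[above]{\small reduction}(c);
\draw[->] (c)--node[left]{\small Section \ref{sec:avg}}(d);
\draw[->] (d)--node[above]{\small Sections \ref{sec:twist}, \ref{sec:gen}}(e);
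\draw[->] (e)--node[above]{\small Section \ref{sec:drift}}(f);
\end{tikzpicture}
\caption{The scheme of the proof.}\label{fig}
\end{figure}

Figure \ref{fig} shows the argument. Near a simple resonance, averaging and reduction give a pendulum, whose saddle produces an invariant cylinder of the true system. The only obstacle to a drift along the cylinder is an invariant torus whose stable and unstable manifolds meet in a degenerate way. We need no lower bound on their splitting.

In the smooth category one removes this degeneracy by a perturbation supported away from the cylinder, which leaves the tori unchanged. An analytic perturbation cannot vanish near the cylinder, and the tori depend on it irregularly. It can, however, have size $\lambda$ on the separatrix and size $\lambda^{13}$ near the cylinder. This is enough because of Proposition \ref{prop:two}: up to an error $r$, all invariant curves of $O(r^4)$-close twist maps with nearly the same rotation number lie on two graphs.

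Several parts of the scheme come from earlier work. The long cylinder is that of \cite{Ber,BKZ}. Applying Birkhoff's theorem to a reachable set goes back to Moeckel \cite{Moe} and Le Calvez \cite{LeC}. Recurrence on the cylinder is used as in \cite{GT,GLS}. The idea that invariant curves form a family of finite dimension, which a perturbation with many parameters can handle all at once, is due to Cheng and Yan \cite{CY}; a different version suited to analytic maps appears in \cite{GT}.

We do not cross strong double resonances, so $\delta$ depends on $f$. We also do not estimate the time of the drift or treat $n>3$.

\section{Averaging and reduction at a resonance}\label{sec:avg}

\subsection{Resonant arcs}

Let $\T=\R/2\pi\Z$, let $h$ be analytic in a bounded domain $\mathcal D\subset\R^3$, and fix $\sigma>0$. Consider the functions that are bounded and holomorphic in the complex $\sigma$-neighbourhood of $\T^3\times\mathcal D$ and real on $\T^3\times\mathcal D$, with the supremum norm. We let $\cB$ be this Banach space, or any closed subspace of it that contains all the potentials $f=f(\theta)$.

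Fix a primitive vector $k\in\Z^3$, and put
\begin{equation}\label{eq:kappa}
A=1+\sigma|k|_1,\qquad \kappa=e^{-7A}.
\end{equation}
The reason for these values will appear in Section \ref{sec:gen}. After an integer change of angles we write them as $(x,\varphi,t)$, where $x=k\cdot\theta$. The conjugate momenta are $(p_1,p_2,p_3)$, and we set
$$q=(\varphi,t),\qquad P=(p_2,p_3),\qquad \partial_j=\partial/\partial p_j .$$
The resonance $k\cdot\nabla h=0$ becomes $\partial_1h=0$.

Where $\partial_3h\ne0$, we solve $H=E$ in the form $p_3=-K$. The trajectories on the energy level are then those of the $t$-periodic Hamiltonian
$$K=K_0(p_1,p_2)+\e K_1(x,q,p_1,p_2)+O(\e^2),\qquad K_1=f/\partial_3h .$$

\begin{definition}
A compact arc $\Gamma\subset\{h=E,\ \partial_1h=0\}$ is \emph{admissible} if $\partial_3h$, $a:=\partial_1^2K_0$ and $\det D^2K_0$ do not vanish on it. Changing the signs of $t$ and $p_3$ if necessary, we assume that $a>0$.
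\end{definition}

Such an arc is a graph $p_1=p_*(p_2)$. The function $\Omega(p_2)=K_0(p_*(p_2),p_2)$ satisfies $\Omega''=a^{-1}\det D^2K_0\ne0$. For a given $f_0\in\cB$, let $U(x,p_1,p_2)$ be the average of the corresponding function $K_1$ over $q\in\T^2$.

\begin{definition}
The function $f_0$ is \emph{nondegenerate along $\Gamma$} if, for each $p\in\Gamma$, the function $U(\cdot,p)$ attains its maximum at a single point $x_*(p_2)$, this maximum is nondegenerate, and all the points $x_*(p_2)$ lie in an interval of length $\kappa/4$. We then shift $x$ so that $|x_*|\le\kappa/8$.
\end{definition}

The last requirement holds on short arcs. For potentials it holds on the whole arc, since $x_*$ is then constant.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be admissible and let $f_0\in\cB$ be nondegenerate along $\Gamma$. There are a neighbourhood $\cU\subset\cB$ of $f_0$ and a finite set $\Gamma_*\subset\Gamma$ with the following property. For each closed arc $\Gamma'=\Gamma\cap\{p_-\le p_2\le p_+\}$ disjoint from $\Gamma_*$, there are $\e_0,C>0$ and a residual set $\mathcal R\subset\cU$ such that, for all $f\in\mathcal R$ and all $\e\in(0,\e_0)$, the level $\{H=E\}$ contains a trajectory segment that joins $\{p_2=p_-\}$ and $\{p_2=p_+\}$ and whose action stays within $C\sqrt\e$ of $\Gamma'$.
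\end{theorem}

The proof occupies the rest of this section and Sections \ref{sec:drift}--\ref{sec:gen}.

\subsection{The reduced system}

The averaged Hamiltonian $\bar K=K_0+\e U$ is invariant under the shifts of $q$. Reduction at a fixed value of $p_2$ leaves one degree of freedom. In the scaled variables
$$y=\frac{p_1-p_*(p_2)}{\sqrt\e},\qquad I=\frac{p_2}{\sqrt\e},\qquad \tau=\sqrt\e\,t,$$
its equations are
\begin{equation}\label{eq:pend}
\begin{aligned}
dx/d\tau&=ay+O(\sqrt\e),& dy/d\tau&=-\partial_xU+O(\sqrt\e),\\
d\varphi/d\tau&=\e^{-1/2}\Omega'(p_2)+(\partial_1\partial_2K_0)\,y+O(\sqrt\e),\qquad& dI/d\tau&=0 .
\end{aligned}
\end{equation}
The coefficients are evaluated on $\Gamma$. For bounded $y$, the error estimates hold with any fixed number of derivatives in the scaled variables.

The first line describes a pendulum with a saddle near $(x_*,0)$. Its upper separatrix joins this saddle to its translate by $2\pi$. Fix $y_0$ larger than the height of the separatrices along $\Gamma$, and put $\cN=\{|y|<y_0\}$.

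Let $\chi(p_2)$ be a cutoff function equal to $1$ near $[p_-,p_+]$, and set
$$\widetilde K=\bar K+\chi\,(K-\bar K).$$
It suffices to find the required trajectory for $\widetilde K$ inside $\cN$. We fix a large integer $\ell$ and, for later use, allow $f$ to be merely smooth.

\begin{lemma}\label{lem:avg}
For every $\rho>0$ there are a finite set $\Gamma_*\subset\Gamma$ and a $C^{\ell+3}$-neighbourhood $\cU^\infty$ of $f_0$ with the following property. If the support of $\chi$ avoids $\Gamma_*$, $f\in\cU^\infty$ and $\e$ is small enough, then the flows of $\widetilde K$ and $\bar K$ over any $\tau$-interval of length at most $3$ are $\rho$-close in $C^\ell$ on $\{|y|\le y_0+1\}$, in the scaled variables.
\end{lemma}

\begin{proof}
Write $K-\bar K=\e T+\e R$, where $T$ is the sum of the harmonics $e^{im\cdot q}$, $0<|m|\le m_0$, of the function $K_1$ computed for $f_0$. The $C^{\ell+2}$-norm of $R$ is as small as we wish if $m_0$ is large, $f$ is close to $f_0$ and $\e$ is small. Fix $m_0$. Let $\Gamma_*$ consist of the endpoints of $\Gamma$ and of the points where $m_1\Omega'+m_2=0$ for some $0<|m|\le m_0$. This set is finite because $\Omega''\ne0$.

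The equation $(\Omega'\partial_\varphi+\partial_t)w=\chi T$ now has a smooth solution. In the scaled variables the canonical transformation generated by $\e w$ is $O(\sqrt\e)$-close to the identity. Since $\nabla K_0=(0,\Omega')+O(\sqrt\e)$ for bounded $y$, it takes $\widetilde K$ to $\bar K+\e\chi R+O(\e^{3/2})$. The derivatives of $\chi$ in $I$ are $O(\sqrt\e)$. Hence the transformed vector field differs from \eqref{eq:pend} by a $C^\ell$-small term. The right-hand side of \eqref{eq:pend} is large, but its derivatives are bounded uniformly in $\e$, so Gronwall's inequality gives the claim.
\end{proof}

\subsection{The invariant cylinder}

We work in the extended phase space, with $t\in\T$. In the next statement, ``close'' means as close as we wish when $\rho$ and $\e_0$ are small. The required value of $\rho$ depends only on $f_0$, $\Gamma$ and $\kappa$. We fix it, and put $\cU=\cU^\infty\cap\cB$.

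\begin{proposition}\label{prop:cyl}
For $f\in\cU^\infty$ and $0<\e<\e_0$ the flow of $\widetilde K$ has the following properties.

$(a)$ It has a normally hyperbolic invariant manifold $\Lambda$, which is a $C^2$ graph over $(\varphi,I,t)$ close to $\{x=x_*,\,y=0\}$ and is the largest invariant set in a fixed neighbourhood of the latter. Its time slices are annuli bounded by invariant circles. The \emph{inner flow}, that is, the flow on $\Lambda$, preserves an area form whose density in $(\varphi,I)$ is close to $1$. Over a time $\tau\in[0,3]$ its derivative is close to the shear $(\delta\varphi,\delta I)\mapsto(\delta\varphi+\Omega''\tau\,\delta I,\ \delta I)$.

$(b)$ Each $z\in\Lambda$ has one-dimensional fibers $W^u(z)$ and $W^s(z)$ in its time slice. Follow the upper branch of $W^u(z)$ from $x\approx0$, and that of $W^s(z)$ from $x\approx2\pi$. Over $\kappa\le x\le2\pi-\kappa$ they are graphs in $\cN$ on which $\dot x>0$. The part of the unstable branch before $x=\kappa$ stays in the strip $|x|\le\kappa$ in backward time. The part of the stable branch after $x=2\pi-\kappa$ stays in this strip in forward time.

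$(c)$ Let $\Pi^u(z)$ and $\Pi^s(z)$ be the points where these branches meet the section $S=\{x=\pi\}$, on which we use the coordinates $(q,P)$. The maps $\Pi^{u,s}$ are $C^1$ diffeomorphisms of $\Lambda$ onto hypersurfaces
$$\Sigma^{u,s}=\{p_3+K^{u,s}(q,p_2)=0\}\subset S.$$
They preserve $t$, and their derivatives in $(\varphi,I)$ are close to the identity.

$(d)$ For $\e$ in a compact subinterval of $(0,\e_0)$, all these objects are bounded in $C^1$. In the uniform norm they depend in a Lipschitz way on $\e$ and on $f\in C^{\ell+3}$.
\end{proposition}

\begin{proof}
For $\bar K$ everything is read off from \eqref{eq:pend}. The manifold $\Lambda$ is the union of the saddles, and the fibers project to the separatrices. The maps $\Pi^{u,s}$ preserve $I$ and shift $\varphi$ by smooth functions of $p_2$, whose derivatives in $I$ are $O(\sqrt\e)$. Tangent vectors to $\Lambda$ grow at most linearly in $\tau$, while the normal rates are exponential and uniform in $\e$. Hence the rate conditions for $C^2$ smoothness of the manifold and of its fibrations hold uniformly.

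Now apply the persistence theorem for normally hyperbolic manifolds and their fibrations, with its smooth dependence on parameters \cite{Fen,HPS,DLS}. We apply it to the map over $m$ periods, $1\le2\pi m\sqrt\e\le2$, starting at any time $t$. By Lemma \ref{lem:avg} this map is $C^\ell$-close to the averaged one. The allowed size of the perturbation and the resulting estimates depend only on the rates and on the $C^\ell$ bounds, not on the length of the cylinder; see \cite{Eld}, and \cite{Ber,BKZ} for this particular cylinder. Near the ends of $\Gamma$ we have $\widetilde K=\bar K$ and $I$ is conserved, so the boundary causes no difficulty. Invariance under the flow follows from uniqueness.

The local fibers are extended to the branches in $(b)$ by the flow over a bounded $\tau$-interval. The last assertions of $(b)$ hold because $\dot x>0$ on these branches at $x=\kappa$ and $x=2\pi-\kappa$. The area form in $(a)$ is the restriction of $\e^{-1/2}(dp_1\wedge dx+dp_2\wedge d\varphi)$.
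\end{proof}

By a \emph{torus} we mean a set $\cT\subset\Lambda$ swept out under the inner flow by a continuous graph over $\varphi$ that lies in the slice $t=0$ and is invariant under the period map. Put $\cT^{u,s}=\Pi^{u,s}(\cT)$.

\begin{lemma}\label{lem:tori}
The sets $\cT^{u,s}$ are graphs $P=P^{u,s}(q)$ over $\T^2$. Their time slices have slope at most $1$ in $(\varphi,I)$, and the functions $P^{u,s}$ are Lipschitz, uniformly for $\e$ in a compact subinterval of $(0,\e_0)$. Moreover,
$$P^u-P^s=\nabla b\qquad\text{for a function }b\in C^{1,1}(\T^2).$$
\end{lemma}

\begin{proof}
The inner map preserves the order of points on an invariant graph. By $(a)$, a fixed forward or backward iterate of the map over $m$ periods is close to a large shear, and it would reverse the order of the endpoints of a short chord of slope greater than $1/4$ in absolute value. So the slice $t=0$ has slope at most $1/4$. The slope bound for $\cT^{u,s}$ follows from $(a)$ and $(c)$. The Lipschitz bound in $t$ follows from invariance and $(d)$.

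A Lipschitz loop in $\Lambda$ and its image under $\Pi^u$ bound a cylinder made of unstable fibers. The integral of $dp\wedge d\theta$ over this cylinder is preserved by the flow. It tends to zero in backward time, since the fibers contract faster than the loop can expand. Thus $p\cdot d\theta$ has the same integral over both loops, and likewise for $\Pi^s$; compare \cite{DLS}. The form $p\cdot d\theta$ is closed on $\cT$, because $\cT$ is a Lipschitz surface tangent to the flow. Hence the forms $P^u\cdot dq$ and $P^s\cdot dq$ are closed and have equal periods.
\end{proof}

\section{Split tori and the drift}\label{sec:drift}

\begin{definition}
A torus $\cT$ is \emph{split} if

$i)$ the set $\cT^u\cap\cT^s$ contains no continuum with more than one point, and

$ii)$ no nontrivial orbit segment in $\cT$ is mapped by $\Pi^u$ into $\Sigma^s$.
\end{definition}

\begin{theorem}\label{thm:drift}
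If all tori contained in $\{p_-\le p_2\le p_+\}$ are split, then $\widetilde K$ has a trajectory in $\cN$ that goes from $\{p_2<p_-\}$ to $\{p_2>p_+\}$.
\end{theorem}

We use Birkhoff's theorem in the following form \cite{Mat1}. Let an area-preserving twist map of a closed annulus have an invariant connected open set that contains a neighbourhood of one boundary circle. Suppose that the complement of this set is connected and contains a neighbourhood of the other circle. Then the frontier of the set is a Lipschitz graph.

\begin{proof}
Let $\cO$ be the open set of endpoints of forward orbit segments that lie in $\cN$ and start in $\{p_2<p_-\}$. Suppose that $\cO$ does not meet $\{p_2>p_+\}$.

\smallskip
\emph{Step 1: the last reachable torus.}
Let $X$ be the set of $z\in\Lambda$ such that the local stable fiber of some forward image of $z$ meets $\cO$. This set is open, is invariant in both time directions, and contains $\Lambda\cap\{p_2<p_-\}$. Recurrent points are dense in $\Lambda$ by Poincar\'e's theorem. A recurrent point of $X$ with $p_2>p_+$ would give a point of $\cO$ with $p_2>p_+$. Therefore $\overline X\subset\{p_2\le p_+\}$.

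In the slice $t=0$, let $X_0$ be the component of $\overline X$ containing the lower boundary. Consider the component of the complement of $X_0$ that contains the upper boundary. By Birkhoff's theorem, applied to the map over $m$ periods, its frontier is a graph. This graph is invariant under the period map and sweeps out a torus $\cT\subset\overline X$ in $\{p_-\le p_2\le p_+\}$. By construction,
\begin{equation}\label{eq:max}
\text{the slice of $\cT$ lies in $X_0$, and no point of $X_0$ lies above it.}
\end{equation}

\emph{Step 2: homoclinic jumps.}
Define two continuous functions on $\T^2$ by
$$M(q)=p_3^u(q)+K^s(q,p_2^u(q)),\qquad \beta(q)=p_2^u(q)-p_2^s(q)=\partial_\varphi b .$$
If $M(q)=0$, the point $(q,P^u(q))$ belongs to $\Sigma^s$ and has a \emph{landing point}
$$L(q)=(\Pi^s)^{-1}(q,P^u(q))\in\Lambda.$$
It lies above, on or below $\cT$ according to the sign of $\beta(q)$. Let $Z\subset\{M=0\}$ be the closed set of points in every neighbourhood of which $M$ takes both signs. We claim that
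\begin{equation}\label{eq:jump}
L(Z)\subset\overline X .
\end{equation}

First let $z\in X$ be recurrent. The open set $\cO$ contains a short arc crossing the stable manifold of $\Lambda$ transversally at a point of the stable fiber of a forward image of $z$. By the inclination lemma \cite{Sab}, the forward images of this arc contain subarcs that approach the local unstable fibers along the orbit of $z$. These subarcs are reached without leaving a neighbourhood of $\Lambda$, so they lie in $\cO$. By recurrence, the local unstable fiber of every point of the orbit of $z$ is a limit of arcs in $\cO$.

Carry these arcs to $S$ by the flow. We see that the $\Pi^u$-image of any orbit segment of $z$ is a limit of arcs in $\cO\cap S$. By approximation the same holds for all $z\in\overline X$, and in particular for $z\in\cT$.

Now take $q_0\in Z$. Identify $\cT$ with $\T^2$ by means of $\Pi^u$, and take a small flow box around $q_0$. Suppose that $M$ does not change sign on any orbit segment of the box. The segments with $M\ge0$ and those with $M\le0$ then form two closed families that cover the box, and they are disjoint by condition $ii)$. By connectedness one family is empty, which contradicts $q_0\in Z$.

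So $M$ changes sign on some segment of the box. The approximating arcs in $\cO\cap S$ must then cross $\Sigma^s$. The crossing points lie on stable fibers of points of $X$, and these points tend to $L(q_0)$ as the box shrinks. This proves \eqref{eq:jump}.

\smallskip
\emph{Step 3: a disc of nonzero degree.}
The critical points of $b$ correspond to the points of $\cT^u\cap\cT^s$. Let $q_1$ be a point where $b$ attains its minimum. By condition $i)$, the component of $\{b<b(q_1)+\alpha\}$ containing $q_1$ shrinks to $q_1$ as $\alpha\downarrow0$. Sard's theorem holds for $C^{1,1}$ functions of two variables \cite{Bat}, so we may choose $\alpha$ small with $b(q_1)+\alpha$ a regular value. Filling the holes of this component gives a closed disc $D$ bounded by a regular level curve. The map $\nabla b$ has degree $1$ on $\partial D$.

Since $p_3^s+K^s(q,p_2^s)=0$, we have $M=\partial_tb+c(q)\,\partial_\varphi b$ with a continuous function $c$. Hence $(M,\beta)$ does not vanish on $\partial D$ and has degree $\pm1$ there.

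\smallskip
\emph{Step 4: a continuum of jumps crosses $\cT$.}
We claim that some continuum in $Z\cap D$ joins the disjoint compact sets
$$Z\cap D\cap\{\beta\le0\}\qquad\text{and}\qquad Z\cap\partial D\cap\{\beta>0\}.$$
Otherwise $Z\cap D$ is a union of two disjoint compact sets $Z_-$ and $Z_+$ containing the first and the second set, respectively. Then $\beta>0$ on $Z_+$, and $\beta<0$ on $Z_-\cap\partial D$.

Choose a continuous function $\vartheta\ge0$ that is large on $Z_-$ and vanishes on $Z_+$ and on the compact set $\partial D\cap\{M=0,\ \beta>0\}$. The map $(M,\beta-\vartheta)$ has the same degree on $\partial D$ as $(M,\beta)$. Its zeros form a compact subset of the interior of $D\setminus Z$.

Off $Z$ the function $M$ is locally either nonnegative or nonpositive. By $ii)$ it does not vanish on any open set, so this sign is well defined and locally constant. Add to $M$ a function of that sign which is supported in the interior of $D\setminus Z$ and is nonzero at the zeros just described. The resulting map has no zeros in $D$ and has nonzero degree on $\partial D$, which is impossible. The claim follows.

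By \eqref{eq:jump}, the landing points of this continuum form a continuum in $\overline X$. It meets $\cT$ and contains a point above $\cT$. Moving it along the inner flow to the slice $t=0$, we contradict \eqref{eq:max}.
\end{proof}

\section{Invariant curves of nearby twist maps}\label{sec:twist}

Fix $L\ge1$. In this section we consider pairs $(F,\gamma)$ of the following kind. The map $F$ is a $C^1$ embedding of a fixed annulus into the cylinder $\T\times\R\ni(\varphi,I)$, with a chosen lift. Both $F$ and $F^{-1}$ are $L$-Lipschitz, $\partial_I(\varphi\circ F)\ge1/L$, and $F$ preserves a measure with density between $1/2$ and $2$. The function $\gamma:\T\to[-L,L]$ is $1$-Lipschitz. Its graph lies at distance at least $1$ from the boundary of the annulus and is invariant, and $F$ preserves its two sides.

Let $\alpha:\R\to\R$ be the lift of the induced circle map. Its rotation number is $\lim\alpha^n(\varphi)/2\pi n$. Distances between maps are measured in the uniform norm on lifts.

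\begin{lemma}\label{lem:rec}
There is $c=c(L)>0$ with the following property. Let $0<r<1$, and let $(F,\gamma)$ and $(F',\gamma')$ be two pairs with $\|F-F'\|\le cr^4$. If $\gamma'(\varphi_*)-\gamma(\varphi_*)\ge r$, then there are integers $j$ and $1\le n\le r^{-2}/c$ such that
$$\alpha^n(\varphi_*)<\varphi_*+2\pi j<(\alpha')^n(\varphi_*).$$
\end{lemma}

\begin{proof}
Put $\eta=cr^4$ and
$$\mathcal A=\{\gamma(\varphi)<I<\gamma'(\varphi)-L\eta\}.$$
Let $D$ be the disc of radius $c_1r$ centered at $(\varphi_*,\gamma(\varphi_*)+r/2)$. The small constant $c_1$ will depend only on $L$, and $c$ is chosen after it. The disc lies in $\mathcal A$, at vertical distance at least $r/4$ from both graphs.

If $z\in\mathcal A$, then $Fz$ lies above $\gamma$ and $F'z$ lies below $\gamma'$. So either $Fz\in\mathcal A$, or $Fz$ lies in a strip of width $O(\eta)$ around $\gamma'$. Let $|\cdot|$ be the invariant measure of $F$, and choose an integer $Q=O(r^{-2})$ with $Q|D|>2|\mathcal A|$. The points of $D$ that leave $\mathcal A$ within $Q$ iterates form a set of measure $O(Q\eta)$, which is less than $|D|/2$ for small $c$. The remaining set has its first $Q$ images in $\mathcal A$, so two of them overlap. Therefore there is an orbit $z_i=(\varphi_i,I_i)$, $0\le i\le n$, with $1\le n\le Q$, that stays in $\mathcal A$ and starts and ends in $D$. On the universal cover,
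$$|\varphi_0-\varphi_*|\le c_1r,\qquad|\varphi_n-\varphi_*-2\pi j|\le c_1r$$
for some integer $j$.

The twist condition gives
\begin{equation}\label{eq:between}
\alpha(\varphi_i)\le\varphi_{i+1}\le\alpha'(\varphi_i),\qquad 0\le i<n.
\end{equation}
For the second inequality, the margin $L\eta$ in the definition of $\mathcal A$ compensates for the difference between $F$ and $F'$.

The points $z_0$ and $z_n$ are at distance at least $r/4$ from both graphs in the vertical direction. By the Lipschitz bounds, the distance from $z_{n-1}$ to both graphs is also at least a constant times $r$. Hence for $i=0$ and $i=n-1$ both inequalities in \eqref{eq:between} hold with a margin $c_2r$, where $c_2>0$ depends only on $L$. Take $c_1$ small compared with $c_2/L$. The first margin allows us to replace $\varphi_0$ by $\varphi_*$, and the last one to replace $\varphi_n$ by $\varphi_*+2\pi j$. Since $\alpha$ and $\alpha'$ are increasing, iterating \eqref{eq:between} proves the lemma.
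\end{proof}

\begin{proposition}\label{prop:two}
Consider a family of pairs $(F,\gamma)$ in which any two maps are $cr^4$-close, and all the rotation numbers lie in an interval of length less than $c^2r^4$. Let $\gamma_+$ and $\gamma_-$ be the supremum and the infimum of the functions $\gamma$. Then for every member of the family and every $\varphi$,
$$\min_\pm|\gamma(\varphi)-\gamma_\pm(\varphi)|\le r .$$
\end{proposition}

\begin{proof}
Otherwise there are members of the family passing at least $r$ above and at least $r$ below the point $(\varphi,\gamma(\varphi))$. Applying Lemma \ref{lem:rec} twice, we get
$$\alpha^n(\varphi)<\varphi+2\pi j,\qquad \alpha^{n'}(\varphi)>\varphi+2\pi j',\qquad n,n'\le r^{-2}/c.$$
The lemma also shows that each of $j/n$ and $j'/n'$ lies between two rotation numbers of the family. These fractions therefore differ by less than $1/nn'$, so they are equal. But iteration gives
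$$\varphi+2\pi j'n<\alpha^{nn'}(\varphi)<\varphi+2\pi jn',$$
a contradiction.
\end{proof}

\begin{remark}
Two graphs are needed. The upper and lower separatrices of a pendulum have the same rotation number. If the potential has several equal maxima, an invariant curve can switch between the separatrices at every saddle.
\end{remark}

\section{Analytic perturbations split all tori}\label{sec:gen}

\begin{theorem}\label{thm:gen}
For $f$ in a residual subset of $\cU$ and for every $\e\in(0,\e_0)$, all tori contained in $\{p_-\le p_2\le p_+\}$ are split.
\end{theorem}

Together with Theorem \ref{thm:drift}, this proves Theorem \ref{thm:main}.

Fix $d\in(0,1)$ and $[\e_1,\e_2]\subset(0,\e_0)$. Let $\mathcal Z\subset\cU$ be the set of $f$ for which, at some $\e\in[\e_1,\e_2]$, some torus in $\{p_-\le p_2\le p_+\}$ has one of the following defects:
\begin{itemize}
\item[(I)] $\cT^u\cap\cT^s$ contains a continuum whose projection to $\T^2$ has diameter at least $d$;
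\item[(II)] an orbit segment in $\cT$ of duration $d$ is mapped by $\Pi^u$ into $\Sigma^s$.
\end{itemize}
The set $\mathcal Z$ is closed in $\cU$. Indeed, the tori are uniformly Lipschitz, so by Proposition \ref{prop:cyl}$(d)$ one can pass to the limit in the tori, the continua and the segments. Countably many choices of $d,\e_1,\e_2$ suffice. It is thus enough to approximate a given $f\in\cU$ by functions outside $\mathcal Z$.

Below, $N\to\infty$ is an integer parameter. Constants may depend on $f,d,\e_1,\e_2$, but not on $N$ or on the choices made in the counting argument.

\subsection{The perturbations}

Put $\nu=27$. Let $\mathcal P$ be the space of real trigonometric polynomials on $\T^2$ of degree at most $\nu$ in each variable, with a Euclidean norm. At any $\nu$ distinct points $q_j=(\varphi_j,t_j)$ one can prescribe the value and the gradient of an element of $\mathcal P$. To see this, multiply
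$$\prod_{i\ne j}\big(2-\cos(\varphi-\varphi_i)-\cos(t-t_i)\big)$$
by $1$, $\sin(\varphi-\varphi_j)$ and $\sin(t-t_j)$. The bounds are uniform when the points are uniformly separated.

Let $G_N(x)=c_N\sin^{2N}(x/2)$ have integral $1$ over $\T$, so that $c_N=O(\sqrt N)$. For $\psi$ in the unit ball of $\mathcal P$ define the potential
$$g_\psi=\lambda\,G_N(x)\,\psi(q),\qquad\lambda=e^{-AN},$$
and put
$$r=\lambda^3,\qquad\eta=\lambda^{13}.$$
On the complex domain we have $|\sin^{2N}(x/2)|\le e^{N\sigma|k|_1}$. By \eqref{eq:kappa},
$$\|g_\psi\|_{\cB}=O(\sqrt N e^{-N})\to0.$$
Let $\vartheta(x)$ be a fixed cutoff function equal to $1$ for $|x|\le\kappa$ and supported in $|x|\le2\kappa$. Since $\kappa^{2N}=\lambda^{14}$, for large $N$ we have
\begin{equation}\label{eq:small}
\|\vartheta g_\psi\|_{C^{\ell+3}}\le\eta .
\end{equation}
We shall show that the set of $\psi$ with $f+g_\psi\in\mathcal Z$ has measure $O(\lambda)$. This will prove Theorem \ref{thm:gen}.

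\subsection{The effect on the separatrices}

Cover $[\e_1,\e_2]$ by $O(\eta^{-1})$ intervals of length $\eta$. Fix one of them and a point $\e_*$ in it. For $\e$ in this interval we compare three systems:
$$\text{base }(\e_*,f),\qquad\text{perturbed }(\e,f+g_\psi),\qquad\text{truncated }(\e,f+\vartheta g_\psi).$$

Near the upper separatrix, for $\kappa\le x\le2\pi-\kappa$ and $p_2$ near $[p_-,p_+]$, we have $\chi=1$ and $\partial_1H\ne0$. So $x$ can serve as time there. Let $\Psi^\psi_{x'\leftarrow x}$ be the resulting map between sections for the system $(\e_*,f+g_\psi)$, in the coordinates $(q,P)$. Define a map of a neighbourhood of the relevant part of $\Sigma^u$ in $S$ by
$$\Theta_\psi=\Psi^0_{\pi\leftarrow2\pi-\kappa}\circ\Psi^\psi_{2\pi-\kappa\leftarrow\kappa}\circ\Psi^0_{\kappa\leftarrow\pi}.$$
It tends to the identity in $C^1$ as $N\to\infty$.

\begin{lemma}\label{lem:kick}
Let $\zeta=(q,P)$, and let $\psi'\in\mathcal P$ vanish at $q$. Then the derivative of $\Theta_\psi(\zeta)$ with respect to $\psi$ in the direction $\psi'$ equals
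$$\lambda\Big(0,\ -\frac{\e_*\nabla\psi'(q)}{\partial_1H(\zeta)}\Big)+o(\lambda)|\psi'|,$$
uniformly in $\zeta$, $\psi$ and $\e_*$. Here $H$ is the base Hamiltonian.
\end{lemma}

\begin{proof}
With $x$ as time, the Hamiltonian is $-Y(x,q,P)$, where $Y$ is the value of $p_1$ on the energy level. Varying $\psi$ in the direction $\psi'$ changes $-Y$ at the rate $\lambda G_N(x)\,\e_*\psi'(q)/\partial_1H$. By variation of constants, the derivative of $\Psi^\psi$ is the integral in $x$ of $\lambda G_N(x)$ times the Hamiltonian field of $\e_*\psi'/\partial_1H$, carried along by the linearized flow. As $N\to\infty$, these flows and fields converge uniformly to those of the base system, while $G_N$ converges to the delta function at $\pi$. So the derivative of $\Theta_\psi$ is $\lambda$ times the Hamiltonian field of $\e_*\psi'/\partial_1H$ on $S$, up to $o(\lambda)|\psi'|$. Where $\psi'$ vanishes, this field has the stated form.
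\end{proof}

The perturbed and truncated systems coincide in the strip $|x|\le\kappa$. By Proposition \ref{prop:cyl}$(a,b)$ they have the same manifold $\Lambda$, the same inner flow and the same tori. They also have the same unstable branches up to $x=\kappa$, and the same stable branches beyond $x=2\pi-\kappa$. We mark the objects of the truncated system with hats. By \eqref{eq:small} and Proposition \ref{prop:cyl}$(d)$, its inner flow over bounded times, its maps $\widehat\Pi^{u,s}$ and its hypersurfaces $\widehat\Sigma^{u,s}$ are $O(\eta)$-close to those of the base system.

Let $\cT$ be a torus of the perturbed system and let $\zeta\in\cT^u$. Follow $\zeta$ back to $x=\kappa$ by the perturbed system, and then forward to $S$ by the truncated one. This gives a homeomorphism $\zeta\mapsto\widehat\zeta$ of $\cT^u$ onto $\widehat\cT^u$. It is $o(1)$-close to the identity and takes images of inner orbits to images of inner orbits. The same construction at $x=2\pi-\kappa$ shows that
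\begin{equation}\label{eq:hom}
\begin{aligned}
\zeta\in\cT^s\ &\Longrightarrow\ \operatorname{dist}\big(\Theta_\psi\widehat\zeta,\ \widehat\cT^s\big)=O(\eta),\\
\zeta\in\Sigma^s\ &\Longrightarrow\ \operatorname{dist}\big(\Theta_\psi\widehat\zeta,\ \widehat\Sigma^s\big)=O(\eta).
\end{aligned}
\end{equation}

\subsection{Counting the defects}

\emph{Defect }(I).
Choose $m$ with $1\le2\pi m\sqrt{\e_*}\le2$, and scale $I$ by means of $\e_*$. Let $F_t$ be the inner map of the truncated system over $m$ periods, starting at time $t$. The rotation number of $F_t$ on a torus is bounded and does not depend on $t$. Cover its range by $O(\eta^{-1})$ intervals of length $\eta$, and fix one of them.

Consider all triples $(\e,\psi,\cT)$ with $\e$ and the rotation number in the two chosen intervals. For each $t$, the maps $\widehat\Pi^uF_t(\widehat\Pi^u)^{-1}$ and the slices of $\widehat\cT^u$ are pairs as in Section \ref{sec:twist}; if $\Omega''<0$, we use the inverse maps. These maps are $O(\eta)$-close to one another, and $\eta=o(r^4)$. So Proposition \ref{prop:two} applies.

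The two envelopes it provides are uniformly Lipschitz in $q$, by Lemma \ref{lem:tori}. Lift them to the hypersurface $\Sigma^u$ of the base system, and do the same on the stable side. We obtain four uniformly Lipschitz functions
$$P^u_\pm,\ P^s_\pm:\T^2\to\R^2,$$
which \emph{do not depend on $\psi$}. Over each $q$, the graph $\widehat\cT^u$ is $O(r)$-close to one of the two points $P^u_\pm(q)$, and $\widehat\cT^s$ is $O(r)$-close to one of $P^s_\pm(q)$.

Suppose that one of these tori has defect (I). The image of the continuum in $\widehat\cT^u$ projects to a set of diameter at least $d/2$. Hence one of the coordinates $\varphi,t$ covers an arc of length $d/4$ on it. Choose $\nu$ points of this image at which that coordinate takes distinct values from a fixed finite grid. Round the other coordinate to a grid of mesh $r$. This gives one of $O(r^{-\nu})$ uniformly separated tuples $(q_1,\dots,q_\nu)$. By \eqref{eq:hom}, for one of $4^\nu$ choices of signs, the points $\zeta_j=(q_j,P^u_\pm(q_j))$ satisfy
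\begin{equation}\label{eq:D}
D_j(\psi):=P(\Theta_\psi\zeta_j)-P^s_\pm\big(q(\Theta_\psi\zeta_j)\big)=O(r),\qquad j=1,\dots,\nu .
\end{equation}

Now fix the tuple and the signs. Take a $2\nu$-dimensional subspace of $\mathcal P$ whose elements vanish at all the $q_j$, and on which $\psi'\mapsto(\nabla\psi'(q_j))_j$ is an isomorphism with uniformly bounded inverse. If $\psi_1-\psi_2$ belongs to this subspace, Lemma \ref{lem:kick} and the Lipschitz bound on $P^s_\pm$ give
$$\max_j|D_j(\psi_1)-D_j(\psi_2)|\ge c'\lambda\,|\psi_1-\psi_2|$$
for large $N$, with $c'>0$. Hence the solutions of \eqref{eq:D} meet each translate of the subspace in a set of diameter $O(r/\lambda)$. By Fubini's theorem they have measure $O((r/\lambda)^{2\nu})$.

Summing over the two intervals, the tuples and the signs, we bound the measure of the set of $\psi$ that produce defect (I) by
$$O\big(\eta^{-2}\,r^{-\nu}\,(r/\lambda)^{2\nu}\big)=O(\lambda^{\nu-26})=O(\lambda).$$

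\smallskip
\emph{Defect }(II).
The corresponding arc in $\widehat\cT^u$ has duration at least $d/2$, so it passes through $\nu$ times $t_j$ of a fixed finite grid. Round its point at the first of these times to a grid of mesh $r$ in $(\varphi,p_2)$. The arc is then $O(r)$-close to one of $O(r^{-2})$ fixed arcs, each of which is the $\Pi^u$-image of an inner orbit segment of the base system.

Fix such an arc, and let $\zeta_j=(q_j,P_j)$ be its points at the times $t_j$. By \eqref{eq:hom},
$$(p_3+K^s)(\Theta_\psi\zeta_j)=O(r),\qquad j=1,\dots,\nu,$$
where $K^s$ refers to the base system. Vary $\psi$ in a $\nu$-dimensional subspace on which $\psi'(q_j)=\partial_\varphi\psi'(q_j)=0$ and the numbers $\partial_t\psi'(q_j)$ are arbitrary. By Lemma \ref{lem:kick}, the $j$-th expression changes at the rate
$$-\lambda\e_*\,\partial_t\psi'(q_j)/\partial_1H(\zeta_j)+o(\lambda)|\psi'|.$$
As before, the solutions have measure $O((r/\lambda)^\nu)$. The total measure for defect (II) is therefore
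$$O\big(\eta^{-1}\,r^{-2}\,(r/\lambda)^\nu\big)=O(\lambda^{2\nu-19})=O(\lambda).$$

\smallskip
For large $N$ some $\psi$ in the unit ball produces neither defect, so that $f+g_\psi\notin\mathcal Z$. Since $\|g_\psi\|_\cB\to0$, the set $\mathcal Z$ is nowhere dense. This completes the proofs of Theorems \ref{thm:gen} and \ref{thm:main}.\qed

\section{Applications}

\subsection{Generic nearly integrable systems}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Work in a part of $\{h=E\}$ where the second fundamental form is nondegenerate. There the Gauss map is a local diffeomorphism, so the non-asymptotic tangent directions fill an open set of directions in $\R^3$. This set contains a primitive integer vector $k$, tangent at some point $p^0$. In the coordinates of Section \ref{sec:avg} we have $\partial_1h(p^0)=0$, and we may assume $\partial_3h(p^0)\ne0$. The Hessian of $K_0$ is proportional to the second fundamental form. Hence $p^0$ is an interior point of an admissible arc.

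The functions $f_0$ for which $U(\cdot,p^0)$ has a unique maximum point, and that maximum is nondegenerate, form an open set. This set is dense, since one can add to $f_0$ a small multiple of $\cos(x-x_0)$, where $x_0$ is a maximum point. Each such $f_0$ is nondegenerate along a short admissible arc. By Theorem \ref{thm:main}, the conclusion of Theorem \ref{thm:A} holds on a residual subset of a neighbourhood of $f_0$.

The set of exceptions is thus meager near every point of an open dense set. By Banach's category theorem it is meager in $\cB$.
\end{proof}

\begin{example}[Periodic forcing]
Take $h=h_0(p_1,p_2)+p_3$ with $\det D^2h_0\not\equiv0$, and let $\cB$ consist of the functions independent of $p_3$. Theorem \ref{thm:A} then gives a drift of $(p_1,p_2)$ for generic analytic time-periodic perturbations of an integrable system with two degrees of freedom.
\end{example}

\subsection{Natural systems}

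Consider the Hamiltonian $\frac12|p|^2+V(\theta)$ on $T^*\T^3$, and let $\cB$ be the space of potentials. A primitive vector $k$ makes $\T^3$ a principal $\T^2$-bundle over the circle with coordinate $x=k\cdot\theta$. Averaging over the fibers and reduction, as in \cite{YK}, give a pendulum with the averaged potential $\bar V_k(x)$. The resonant velocity directions form the great circle orthogonal to $k$.

\begin{theorem}\label{thm:natural}
For $V$ in a residual subset of $\cB$ the following holds. On each resonant great circle there is a finite set such that, for every closed arc avoiding it and every sufficiently large $E$, some trajectory of energy $E$ has a velocity direction that runs from one end of the arc to the other, within $O(E^{-1/2})$.
\end{theorem}

\begin{proof}
Rescaling the momentum by $\sqrt{2E}$ gives the system \eqref{eq:H} with $h=\frac12|p|^2$, $f=V$ and $\e=1/(2E)$, on the level $\frac12$. Since the sphere is strictly convex, each resonant great circle is a finite union of admissible arcs.

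On such an arc $a=\partial_1^2h/\partial_3h$, so our sign convention means that $\partial_3h>0$. Then $U=\bar V_k(x)/\partial_3h$. Thus $V$ is nondegenerate along all these arcs as soon as $\bar V_k$ has a unique maximum point and this maximum is nondegenerate. This condition is open and dense.

Apply Theorem \ref{thm:main} to countably many arcs $\Gamma'$ that exhaust the complements of the finite sets $\Gamma_*$. For fixed $k$ the exceptional potentials form a meager set, by Banach's category theorem. It remains to take the union over $k$.
\end{proof}

Theorem \ref{thm:B} follows by fixing one resonance and one arc.

\begin{remark}
The points of $\Gamma_*$ include the strong double resonances. Near them only one phase is fast, and the reduced system has two degrees of freedom. It remains open whether trajectories of a generic analytic system cross these points. A positive answer would let the momentum travel along a whole network of resonances.
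\end{remark}

\end{document}
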